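\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\title{Injective objects in categories of generic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Gr}{{\mathcal{G}r}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}

\newtheorem{thmi}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}
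\maketitle

\noindent\textit{Abstract:} Let $\F$ be the category of functors from finitely generated free modules over a finite ring to vector spaces over a field. We prove that every indecomposable injective object of $\F$ takes finite-dimensional values, as Djament conjectured for the field with two elements. In describing characteristic we classify these objects, and we construct each of them by a sequence of pushouts from injective envelopes in Grassmannian functor categories. We deduce a Jordan--H\"older theorem for noetherian functors and an isomorphism between Grothendieck rings of injective objects.

\bigskip
\noindent\textit{Mathematics Subject Classification:} 18A25, 18G05, 20C33; secondary: 16D50, 16E20, 16P60.

\bigskip
\noindent\textit{Keywords:} functor categories, injective envelopes, Grassmannians, Krull filtration, modular representations.

\tableofcontents

\section*{Introduction}

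Let $R$ be a finite ring, $K$ a field, $\E$ the category of finitely generated free left $R$-modules, and $\F$ the category of functors from $\E$ to $K$-vector spaces. Putman--Sam \cite{PS} and Sam--Snowden \cite{SS} proved the artinian conjecture: $\F$ is locally noetherian. Its injective objects are therefore direct sums of indecomposable ones, and it is natural to ask what these are.

When $R=K$ is a finite field, the familiar indecomposable injectives are the envelopes of the simple functors \cite{K1}. Over a prime field they correspond to the indecomposable reduced injective unstable modules over the Steenrod algebra \cite{LS,HLS}. But there are others, because a functor need not have a simple subobject. The first example, for $R=K=\FF$, is the envelope of $\bar P:V\mapsto\FF[V]/\FF[0]$. Djament conjectured that, over $\FF$, all indecomposable injectives take finite-dimensional values \cite[Conjecture 4.1]{Dj}. He pointed out that he could not prove this for the envelope of $\bar P$, even assuming his conjectural description of the Krull filtration of $\F$. We prove the conjecture in a stronger form.

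\begin{thmi}\label{A}
For every finite ring $R$ and every field $K$, each term of the minimal injective resolution of a finitely generated object of $\F$ takes finite-dimensional values. In particular, every indecomposable injective object of $\F$ takes finite-dimensional values.
\end{thmi}

This does not follow formally from noetherianity. Graded $K[x,y]$-modules are also functors on a category with finite morphism sets, and the envelope of $K[x,y]$ is infinite-dimensional in every degree.

The essential case is \emph{describing characteristic}: $K$ has characteristic $p$ and the order of $R$ is a power of $p$. We assume this for the rest of the introduction. We use Djament's category $\F_\Gr$ of Grassmannian functors \cite{Dj0}, which Section~\ref{s2} extends to rings. If $R$ is a field, its objects are the functors of pairs $(V,W)$ with $W$ a subspace of $V$, and $\dim W$ is called the \emph{level}. There are adjoint functors $\omega:\F_\Gr\to\F$ and $\iota:\F\to\F_\Gr$, given by
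$$\omega X(V)=\bigoplus_W X(V,W),\qquad \iota F(V,W)=F(V).$$
Let $\Theta F$ be the largest locally finite subobject of $\iota F$, and let $X_{\le n}$ be the part of $X$ in levels at most $n$.

\begin{thmi}[Structure of injectives]\label{B}
For a simple object $S$ of $\F_\Gr$, let $J_S$ be the injective envelope of $\omega S$.
\begin{enumerate}
\item The assignment $S\mapsto J_S$ is a bijection from the isomorphism classes of simple objects of $\F_\Gr$ to those of indecomposable injective objects of $\F$.
\item The functor $J_S$ is the union of the sequence $\omega S=G_{-1}\subset G_0\subset G_1\subset\cdots$ in which $G_n$ is the pushout of
$$G_{n-1}\longleftarrow\omega Y_n\longrightarrow\omega E_n .$$
Here $Y_n=(\Theta G_{n-1})_{\le n}$, and $E_n$ is its injective envelope among objects of level at most $n$. The object $E_n$ is artinian and $E_n/Y_n$ is concentrated in level $n$.
\item There is a constant $c$ such that $\dim J_S(R^v)\le e^{cv^4}$ for all $v\ge1$.
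\end{enumerate}
\end{thmi}

For $R=K=\FF$, the indecomposable injectives are thus indexed by pairs of $2$-regular partitions, by \cite[Proposition 2.6]{Dj}. We obtain no closed formula for their dimensions. The exponent $4$ may not be optimal, but it cannot be lowered below $2$ (Proposition~\ref{example}).

The functors $\Hom(-,J_S)$ count subquotients. For finitely generated $F$, let $[F:S]$ be the supremum, over all finite filtrations of $F$, of the number of layers isomorphic to a nonzero subobject of $\omega S$.

\begin{thmi}\label{C}
The multiplicity $[F:S]$ is finite and additive on short exact sequences. It equals $\dim\Hom(F,J_S)/\dim\End(S)$.
\end{thmi}

Ordinary composition factors do not give this finiteness. Over $\FF$, the factors of $\bar P$ are the exterior powers $\Lambda^d$, and the multiplicity of $\Lambda^d$ in $\bar P^{\otimes2}$ tends to infinity with $d$.

Section 4 of \cite{Dj} ends with two further problems: whether a tensor product of indecomposable injectives has finitely many indecomposable summands, and what ring the injectives form. Call an injective functor \emph{admissible} if, for each $n$, it has finitely many summands $J_S$ with $S$ of level $n$, counted with multiplicity. Such functors take finite-dimensional values, and the terms of the resolutions in Theorem~\ref{A} are admissible.

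\begin{thmi}\label{Dthm}
\begin{enumerate}
\item Tensor products of injective functors are injective, and tensor products of admissible ones are admissible.
\item The functor $\Theta$ induces an isomorphism from the Grothendieck ring of admissible injectives of $\F$ to the Grothendieck ring of those injectives $X$ of $\F_\Gr$ for which every $X_{\le n}$ is artinian.
\item For $R=K=\FF$, the tensor square of the envelope of $\bar P$ has infinitely many non-isomorphic indecomposable summands.
\end{enumerate}
\end{thmi}

The heart of the article is the construction in Section~\ref{s5}. Its $n$-th step makes $\Theta G$ injective in level $n$ and leaves the lower levels unchanged. The artinian conjecture keeps each step finite-dimensional, and only finitely many steps affect a given value of the functor.

Two preliminary results are needed. The first is Djament's vanishing theorem for $\omega$ \cite{Dj0}. We extend it to rings by the dimension-shifting method of \cite[Theorem 7.1]{Dj}. The second is a d\'evissage of finitely generated functors into subobjects of the $\omega S$. For $R=K=\FF$ it amounts to the extremely strong artinian conjecture \cite[Conjecture 2.12]{Dj}, whose low levels are treated in \cite{P1,Dj,Dj3}. We need it at every level, so we include a proof. The idea of isolating one Grassmannian component of an element goes back to Powell's simplicity theorem \cite{P2} and to \cite[\S9]{Dj}. We carry it out with ideals of group algebras and an equivariant Artin--Rees lemma.

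Injectives are better understood in non-describing characteristic. There $\F$ is locally finite \cite{K2,DG}, and for $\mathrm{VI}$-modules in characteristic zero a classification can be found in \cite{Nag}. The closest argument to ours is that of Ganapathy \cite{Gan}, who controls injective envelopes inductively along a chain of subcategories. His subcategories are locally finite and have finitely many simple objects; both properties fail here. Our pushouts also resemble Ringel's construction of tilting modules \cite{Rin} and the Braden--MacPherson algorithm \cite{BM}.

\subsection*{Notation and conventions}

\begin{enumerate}
\item Except in Theorem~\ref{noeth}, \S\ref{mixed} and Proposition~\ref{tens}, \emph{$K$ has characteristic $p>0$ and $R$ is a nonzero ring of $p$-power order}.
\item An object is \emph{finite} if it has finite length, and \emph{locally finite} if it is the sum of its finite subobjects. \emph{Envelope} means injective envelope.
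\item All our source categories have finite morphism sets. An object $c$ of such a category gives a standard projective $P_c=K[\Hom(c,-)]$ and a standard injective $I_c=K^{\Hom(-,c)}$, with $\Hom(P_c,X)=X(c)$ and $\Hom(X,I_c)=X(c)^*$. An artinian functor has a finite essential socle, so it embeds in a finite sum of standard injectives.
\item We use these properties of a locally noetherian Grothendieck category \cite{Gab}. Direct sums of injectives are injective. Every injective is a direct sum of indecomposables, with well-defined multiplicities. An object $J$ is injective if $\Ext^1(F,J)=0$ for all noetherian $F$. The locally finite objects form a localizing subcategory.
\end{enumerate}

\part{Recollections}

\section{The category $\F$}

\begin{theo}[Putman--Sam, Sam--Snowden]\label{noeth}
For every finite ring $R$ and field $K$, the functors $P_V$ are noetherian and the functors $I_V$ are artinian.
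\end{theo}

See \cite[Theorem 1.1]{Kra} for a version that does not assume $R$ commutative. The second assertion is dual to the first one for $R^{op}$.

The difference functor $\Delta$ is defined by the splitting $F(U\oplus R)=F(U)\oplus\Delta F(U)$. A functor is \emph{polynomial of degree $<N$} if $\Delta^NF=0$, or equivalently if its $N$-th cross effect vanishes. The next lemma is classical.

\begin{lm}\label{poly}
\begin{enumerate}
\item Let $A$ be an additive functor from $\E$ to abelian groups, and let $\mathfrak a$ be the augmentation ideal of $K[A]$. Then $K[A]/\mathfrak a^N$ has degree $<N$, and every morphism from $K[A]$ to a functor of degree $<N$ vanishes on $\mathfrak a^N$.
\item An object of $\F$ is finite if and only if it is polynomial and takes finite-dimensional values.
\end{enumerate}
\end{lm}

\begin{proof}
The functor $\mathfrak a^j/\mathfrak a^{j+1}$ is a quotient of $(K\otimes_{\mathbb Z}A)^{\otimes j}$. A product $\prod_{i=1}^N([a_i]-1)$ is the image, under the sum map $U^N\to U$, of an element of the $N$-th cross effect. This gives the first assertion.

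A nonzero functor of degree $<N$ is nonzero on $R^N$, which bounds the length of a polynomial functor with finite-dimensional values. Conversely, a finite functor is finitely generated and embeds in a finite sum of functors $I_V$. Since $\Hom(U,V)$ is a finite $p$-group, the augmentation ideal of its group algebra is nilpotent. Hence $I_V$ is the union of the duals of the $K[\Hom(-,V)]/\mathfrak a^N$, which are polynomial.
\end{proof}

\section{Grassmannian functors over a finite ring}\label{s2}

For a field, the definitions of this section are those of \cite{Dj0}.

\subsection{Definitions}

For $V$ in $\E$, put $V^*=\Hom_R(V,R)$ and $\nu V=\Hom_{\mathbb Z}(V^*,\mathbb Q/\mathbb Z)$. Then $\nu$ is a covariant additive functor to finite left $R$-modules. If $R$ is a field we identify $\nu V$ with $V$.

Let $\Gr(V)$ be the finite set of submodules of $\nu V$. For $W\in\Gr(V)$, let $\ell(W)$ be its length and $W^\perp\subset V^*$ its annihilator. The map $W\mapsto W^\perp$ is an order-reversing bijection onto the submodules of $V^*$. For $f:V\to V'$ we write $f(W)$ for $(\nu f)(W)$, so that $f(W)^\perp=\{l\mid l\circ f\in W^\perp\}$. Put
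$$A_W(U)=\{\phi\in\Hom(V,U)\mid\phi(W)=0\}.$$
Then $A_W(R^u)=(W^\perp)^u$, and consequently
\begin{equation}\label{sum}
A_W+A_{W'}=A_{W\cap W'}.
\end{equation}

\begin{defi}
The category $\E_\Gr$ has objects the pairs $(V,W)$ with $W\in\Gr(V)$. A morphism $(V,W)\to(V',W')$ is a linear map $f$ with $f(W)=W'$. The \emph{level} of $(V,W)$ is $\ell(W)$. We write $\F_\Gr$ for the category of functors from $\E_\Gr$ to $K$-vector spaces.
\end{defi}

The functors $\omega$ and $\iota$ are given by the formulas of the introduction, with $W$ running over $\Gr(V)$. Both are exact and $\omega$ is left adjoint to $\iota$, so $\Ext^*(\omega X,F)\simeq\Ext^*(X,\iota F)$. Sorting linear maps by the image of a submodule gives
\begin{equation}\label{std}
\omega P_{(V,W)}=P_V,\qquad \iota I_V=\bigoplus_{W}I_{(V,W)},\qquad
I_{(V,W)}\otimes I_{(V',W')}=\bigoplus_C I_{(V\oplus V',C)},
\end{equation}
where $C$ runs over the submodules of $W\oplus W'$ that project onto both factors.

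Morphisms do not raise the level. Hence each $X$ in $\F_\Gr$ has a subobject $X_{\le n}$ that agrees with $X$ in levels $\le n$ and vanishes elsewhere. The objects with $X=X_{\le n}$ are said to have \emph{level at most $n$}; they form a subcategory $\F_{\Gr,\le n}$, in which the $(I_c)_{\le n}$ are injective. A simple object $S$ is concentrated in one level, denoted by $\ell(S)$.

An object $X$ of level at most $n$ has a resolution by sums of projectives $P_c$ of level at most $n$. For such $X$ we therefore have
\begin{equation}\label{trunc}
\Ext^*_{\F_\Gr}(X,Z)\simeq\Ext^*_{\F_{\Gr,\le n}}(X,Z_{\le n}).
\end{equation}

We regard $W\in\Gr(V)$ as an element of $\Gr(V\oplus U)$, so that $X(V\oplus-,W)$ is an object of $\F$. The splitting $X(V\oplus R,W)=X(V,W)\oplus\Delta X(V,W)$ defines the difference functor of $\F_\Gr$. An object is \emph{polynomial} if a power of $\Delta$ kills it.

\subsection{Finiteness properties}

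Define an exact functor $\sigma_n:\F_\Gr\to\F$, which commutes with $\Delta$, by
$$\sigma_nX=\bigoplus_{W\in\Gr(R^n),\ \ell(W)\le n}X(R^n\oplus-,W).$$

\begin{lm}\label{faith}
We have $\sigma_nX=0$ if and only if $X_{\le n}=0$.
\end{lm}

\begin{proof}
Let $\ell(W)\le n$. The module $V^*/W^\perp$ is generated by the classes of $n$ linear forms, which define a map $g:V\to R^n$. Expressing the coordinates of $V$ in terms of these forms modulo $W^\perp$ gives $h:R^n\to V$ with $(1-hg)(W)=0$. The maps $(g,1-hg):V\to R^n\oplus V$ and $(h,1):R^n\oplus V\to V$ exhibit $(V,W)$ as a retract of $(R^n\oplus V,g(W))$. The lemma follows.
\end{proof}

\begin{pr}\label{fin}
\begin{enumerate}
\item The category $\F_\Gr$ is locally noetherian, and the objects $(I_c)_{\le n}$ are artinian.
\item The object $X_{\le n}$ is artinian if and only if $\sigma_nX$ is artinian.
\item A finitely generated object of $\F_\Gr$ is finite if and only if it is polynomial.
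\end{enumerate}
\end{pr}

\begin{proof}
By Lemma~\ref{faith}, $\sigma_n$ preserves strict inclusions between objects of level at most $n$. We have
\begin{align*}
P_{(V,W)}(V'\oplus-,W')&=\bigoplus_{(V,W)\to(V',W')}K[A_W],\\
I_{(V,W)}(V'\oplus-,W')&=\bigoplus_{(V',W')\to(V,W)}I_V,
\end{align*}
and $K[A_W]\subset P_V$. By Theorem~\ref{noeth}, $\sigma_nP_c$ is noetherian and $\sigma_nI_c$ is artinian. This proves the first assertion. It also shows that $\sigma_n$ preserves noetherian objects and artinian objects, which gives the second.

A finitely generated $X$ has finite-dimensional values and level at most some $n$. It is finite, or polynomial, exactly when $\sigma_nX$ is. Lemma~\ref{poly} gives the last assertion.
\end{proof}

\begin{defi}
An object $X$ of $\F_\Gr$ is \emph{levelwise artinian} if every $X_{\le n}$ is artinian.
\end{defi}

These objects form a Serre subcategory that contains the $I_c$. They are locally finite and take finite-dimensional values. By \eqref{std}, they are closed under tensor products.

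\part{Preliminaries on the functor $\omega$}

\section{Cohomological vanishing}

Call an object $Z$ of $\F_\Gr$ \emph{perfect} if $\Ext^*(X,Z)=0$ for all finite $X$. Following \cite{Dj0}, define a subobject $\I Y$ of $\iota\omega Y$ by
$$\I Y(V,W)=\bigoplus_{B\subset W}Y(V,B).$$
The unit of the adjunction is the inclusion $Y\to\I Y$ of the summand $B=W$. If $Y$ vanishes in levels $<n$, the unit is an isomorphism in levels $\le n$.

\begin{theo}[Djament, for a field]\label{van}
For every $Y$ in $\F_\Gr$, the object $\iota\omega Y/\I Y$ is perfect.
\end{theo}

\begin{proof}
The pair $(V\oplus R,W)$ is the product of $(V,W)$ and $(R,0)$ in $\E_\Gr$. Hence the functor $X\mapsto X(-\oplus R,-)$ is left adjoint to $-\otimes I_{(R,0)}$. Now $I_{(R,0)}(V,W)$ is the space of functions on $W^\perp$. Let $\bar I(V,W)$ be the subspace of functions vanishing at $0$. Splitting off the constants, we see that $\Delta$ is left adjoint to $-\otimes\bar I$. Both functors are exact.

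Consider the triples $(V,W,B)$ with $W,B\in\Gr(V)$, a morphism being a linear map $f$ with $f(W)=W'$ and $f(B)=B'$. Let $\mathcal M$ be the category of functors on triples that vanish whenever $B\subset W$. For $M$ in $\mathcal M$ put $\omega'M(V,W)=\bigoplus_BM(V,W,B)$. The functor $\omega'$ is exact, and $\iota\omega Y/\I Y$ is of the form $\omega'M$.

Let $\chi_B\in\bar I(V,W)$ be the indicator function of $W^\perp\setminus B^\perp$. It is natural in the triple, and it is nonzero when $B\not\subset W$. Thus $m\mapsto m\otimes\chi_B$ is a monomorphism $M\to M\otimes\bar I$ in $\mathcal M$. With $M'$ its cokernel, we get an exact sequence
$$0\to\omega'M\to\omega'M\otimes\bar I\to\omega'M'\to0.$$

We show by induction on $i$ that $\Ext^i(X,\omega'M)=0$ for all polynomial $X$ and all $M$ in $\mathcal M$. Vanishing in degree $i-1$, which is trivial for $i=0$, gives an injection
$$\Ext^i(X,\omega'M)\hookrightarrow\Ext^i(X,\omega'M\otimes\bar I)\simeq\Ext^i(\Delta X,\omega'M).$$
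We iterate it until $\Delta^NX=0$. Finite objects are polynomial, so the theorem follows.
\end{proof}

\section{D\'evissage of finitely generated functors}

\subsection{The ideals $\pp_W$}

The space $P_V(U)$ is the group algebra of the abelian group $\Hom(V,U)$, so $P_V$ is a functor to commutative algebras. An \emph{ideal} of $P_V$ is a subfunctor whose values are ideals.

\begin{nota}
For $W\in\Gr(V)$, let $\pp_W$ be the ideal of $P_V$ generated by the elements $[\phi]-1$ with $\phi\in A_W$.
\end{nota}

By \eqref{sum}, $\pp_W+\pp_{W'}=\pp_{W\cap W'}$.

\begin{lm}\label{ann}
For each $N$ there is a finite quotient $Q_N$ of $P_{(V,W)}$ with $\omega Q_N=P_V/\pp_W^N$. For $Z$ in $\F_\Gr$ and $z\in Z(V,W)$, the following are equivalent:
\begin{enumerate}
\item $z$ generates a finite subobject of $Z$;
\item the morphism $u_z:K[A_W]\to Z(V\oplus-,W)$, $[\phi]\mapsto(1,\phi)_*z$, vanishes on a power of the augmentation ideal;
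\item the morphism $P_{(V,W)}\to Z$ defined by $z$ factors through some $Q_N$.
\end{enumerate}
\end{lm}

\begin{proof}
The space $\pp_W^N(U)$ is spanned by the elements
$$[\psi]\prod_{i=1}^N([\phi_i]-1),\qquad\psi\in\Hom(V,U),\ \phi_i\in A_W(U).$$
Such an element lies in the summand $P_{(V,W)}(U,\psi(W))$ of $P_V(U)$. Hence $\pp_W^N$ is the image under $\omega$ of a subobject of $P_{(V,W)}$. Let $Q_N$ be the quotient. Each $Q_N(V'\oplus-,W')$ is a quotient of a sum of copies of $K[A_W]/\mathfrak a^N$. So $\Delta^NQ_N=0$, and $Q_N$ is finite by Proposition~\ref{fin}.

It follows that (3) implies (1). Proposition~\ref{fin} and Lemma~\ref{poly} show that (1) implies (2). Finally, the image in $Z$ of the displayed element is obtained from $u_z(\prod([\phi_i]-1))$ by applying $(\psi,1):V\oplus U\to U$. So (2) implies (3).
\end{proof}

We use the following theorem of Hillar and Sullivant \cite{HS}, which goes back to Cohen \cite{Coh}. \emph{An ideal of $K[x_{ij}\mid1\le i\le r,\ j\in\mathbb N]$ that is stable under permutations of the index $j$ is generated by finitely many orbits.}

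\begin{lm}[Artin--Rees]\label{AR}
For $B_1,\dots,B_s\in\Gr(V)$, not necessarily distinct, there is an $N$ with $\bigcap_i\pp_{B_i}^N\subset\prod_i\pp_{B_i}$.
\end{lm}

\begin{proof}
By induction on $s$, it suffices to show that for $\pp=\pp_B$ and any ideal $\mathfrak c$ of $P_V$ there is an $N$ with $\pp^N\cap\mathfrak c\subset\pp\mathfrak c$.

Let $\Lambda=\bigcup_uP_V(R^u)$. It is the group algebra of $\bigoplus_{j\in\mathbb N}V^*$; write $l_j$ for the copy of $l\in V^*$ in the $j$-th summand. Let $\pp_\infty$ and $\mathfrak c_\infty$ be the ideals of $\Lambda$ obtained in the same way. The Rees algebra $\bigoplus_a\pp_\infty^at^a$ is generated by the elements $[l_j]$ with $l\in V^*$ and $t([l_j]-1)$ with $l\in B^\perp$. It is thus an equivariant quotient of a polynomial ring of the above type.

The ideal $\bigoplus_a(\pp_\infty^a\cap\mathfrak c_\infty)t^a$ is stable under permutations. It is therefore generated in degrees $<N$ for some $N$, and
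$$\pp_\infty^N\cap\mathfrak c_\infty=\sum_{a<N}\pp_\infty^{N-a}(\pp_\infty^a\cap\mathfrak c_\infty)\subset\pp_\infty\mathfrak c_\infty .$$
To conclude, apply the retraction of algebras $\Lambda\to P_V(R^u)$, which sends $\pp_\infty$ into $\pp(R^u)$ and $\mathfrak c_\infty$ into $\mathfrak c(R^u)$.
\end{proof}

\subsection{The subcategories $\D_n$}

\begin{defi}
Let $\D_n$ be the class of functors that have a finite filtration in which each layer embeds in some $\omega S$, with $S$ simple and $\ell(S)\le n$. Put $\D_{-1}=\{0\}$.
\end{defi}

The class $\D_n$ is closed under subobjects and extensions. It contains $\omega X$ for every finite $X$ of level at most $n$. Its objects are noetherian, since $\omega S$ is a quotient of some $P_V$.

\begin{theo}\label{dev}
Each $\D_n$ is a Serre subcategory of $\F$. If $S$ is simple of level $n$ and $H$ is a nonzero subobject of $\omega S$, then $\omega S/H$ lies in $\D_{n-1}$. Every finitely generated functor lies in some $\D_n$.
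\end{theo}

\begin{proof}
We prove the first two assertions by induction on $n$. Take a nonzero $x\in H(V)$. Write $x=\sum x_{W'}$ with $x_{W'}\in S(V,W')$, where $W'$ runs over the elements of $\Gr(V)$ of length $n$. Choose $W$ with $x_W\ne0$.

By Lemma~\ref{ann} there is an $N$ such that, for every $W'$, the morphism $P_V\to\omega S$ defined by $x_{W'}$ vanishes on $\pp_{W'}^N$. Hence the morphisms defined by $x$ and by $x_W$ agree on
$$\mathfrak b=\prod_{W'\ne W}\pp_{W'}^N .$$
Since $x_W$ generates $S$, it generates $\omega S$. It therefore defines an epimorphism $P_V\to\omega S/H$, whose kernel contains
$$\pp_W^N+\mathfrak b\ \supset\ \prod_{W'\ne W}(\pp_W^N+\pp_{W'}^N)\ \supset\ \prod_{W'\ne W}\pp_{W\cap W'}^{2N}.$$
If the product is empty, as it is for $n=0$, then $\omega S/H=0$. Otherwise, by Lemma~\ref{AR}, the kernel contains $\bigcap_{W'\ne W}\pp_{W\cap W'}^M$ for some $M$. So $\omega S/H$ is a subquotient of
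$$\bigoplus_{W'\ne W}P_V/\pp_{W\cap W'}^M .$$
As $\ell(W\cap W')<n$, this sum lies in $\D_{n-1}$ by Lemma~\ref{ann}. By induction, so does $\omega S/H$.

It follows that a proper quotient of a subobject of $\omega S$ lies in $\D_{n-1}$ whenever $\ell(S)\le n$. Hence $\D_n$ is closed under quotients.

Finally $\pp_{\nu V}=0$, so Lemma~\ref{ann} shows that $P_V$ lies in $\D_{\ell(\nu V)}$. This gives the last assertion.
\end{proof}

\begin{cor}\label{test}
Let $G$ be a functor and $i_0\ge0$. Suppose that $\Ext^i(\omega S,G)=0$ for all $i\ge i_0$ and all simple $S$ with $\ell(S)\le n$. Then $\Ext^i(F,G)=0$ for all $i\ge i_0$ and all $F$ in $\D_n$.
\end{cor}

\begin{proof}
We may assume $0\ne F\subset\omega S$. Use induction on $n$ and the exact sequence
$\Ext^i(\omega S,G)\to\Ext^i(F,G)\to\Ext^{i+1}(\omega S/F,G)$.
\end{proof}

\part{Main results}

\section{Construction of injective envelopes}\label{s5}

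Recall that $\Theta G$ is the largest locally finite subobject of $\iota G$. For locally finite $X$ we have $\Hom(\omega X,G)=\Hom(X,\Theta G)$. By Lemma~\ref{ann}, $\Theta G(V,W)$ consists of the elements of $G(V)$ whose associated morphism $P_V\to G$ vanishes on a power of $\pp_W$. In particular
\begin{equation}\label{value}
\Theta G(V,\nu V)=G(V).
\end{equation}

\begin{defi}\label{adm}
A functor $G$ is \emph{admissible} if $\Theta G$ is levelwise artinian and $\iota G/\Theta G$ is perfect. An admissible functor is \emph{$n$-injective} if $(\Theta G)_{\le n}$ is injective in $\F_{\Gr,\le n}$. The last condition is empty for $n=-1$.
\end{defi}

For injective functors this agrees with the terminology of the introduction, as we check in Section~\ref{s8}. Direct summands of admissible functors are admissible. By \eqref{value}, \emph{admissible functors take finite-dimensional values}.

\begin{pr}\label{admpr}
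\begin{enumerate}
\item If $Y$ is levelwise artinian, then $\omega Y$ is admissible and $\Theta\omega Y=\I Y$.
\item Let $0\to G'\to G\to G''\to0$ be exact, with $G'$ admissible. Then $0\to\Theta G'\to\Theta G\to\Theta G''\to0$ is exact, and $G$ is admissible if and only if $G''$ is.
\item If $G$ is admissible and $n$-injective, then $\Ext^i(F,G)=0$ for all $i>0$ and $F$ in $\D_n$.
\end{enumerate}
\end{pr}

\begin{proof}
(1) The functor $\sigma_n\I Y$ is a finite sum of direct summands of $\sigma_nY$. So $\I Y$ is levelwise artinian by Proposition~\ref{fin}, and in particular locally finite. By Theorem~\ref{van}, the quotient $\iota\omega Y/\I Y$ is perfect, so it has no nonzero finite subobject.

(2) The functor $\Theta$ is left exact. Let $X\subset\Theta G''$ be finite. The extension
$$0\to\iota G'/\Theta G'\to\iota G/\Theta G'\to\iota G''\to0$$
splits over $X$, because its first term is perfect. Hence $X$ is the image of a subobject of $\iota G$ that is an extension of $X$ by $\Theta G'$, and so is locally finite. This proves exactness. The quotients $\iota(-)/\Theta(-)$ then also form a short exact sequence, and the assertion on admissibility follows.

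(3) For $S$ simple we have $\Ext^i(\omega S,G)\simeq\Ext^i(S,\iota G)\simeq\Ext^i(S,\Theta G)$. By \eqref{trunc} this vanishes if $i>0$ and $\ell(S)\le n$. Apply Corollary~\ref{test}.
\end{proof}

The next proposition is the inductive step of the construction.

\begin{pr}\label{step}
Let $G$ be admissible and $(n-1)$-injective. Let $E$ be the envelope of $Y=(\Theta G)_{\le n}$ in $\F_{\Gr,\le n}$. Let $G'$ be the pushout of $G\leftarrow\omega Y\to\omega E$, where the left arrow is adjoint to the inclusion $Y\subset\iota G$. Then:
\begin{enumerate}
\item $E$ is artinian, $C=E/Y$ is concentrated in level $n$, and there is an exact sequence $0\to G\to G'\to\omega C\to0$;
\item $G'$ is admissible and $(\Theta G')_{\le n}\simeq E$, so that $G'$ is $n$-injective;
\item $G\subset G'$ is an essential extension.
\end{enumerate}
\end{pr}

\begin{proof}
(1) The object $Y$ is artinian, so $E$ is a summand of a finite sum of objects $(I_c)_{\le n}$. These are artinian by Proposition~\ref{fin}. The inclusion $Y_{\le n-1}\subset E_{\le n-1}$ is essential and its source is injective in $\F_{\Gr,\le n-1}$, so it is an equality. The exact sequence comes from the exactness of $\omega$.

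(2) By Proposition~\ref{admpr}, $\omega C$ and $G'$ are admissible. The pushout gives a morphism from $0\to\omega Y\to\omega E\to\omega C\to0$ to the sequence in (1). Its adjoint is a commutative diagram
$$\begin{array}{ccccccccc}
0&\to&Y&\to&E&\to&C&\to&0\\
&&\|&&\downarrow&&\downarrow\\
0&\to&(\Theta G)_{\le n}&\to&(\Theta G')_{\le n}&\to&(\I C)_{\le n}&\to&0
\end{array}$$
whose lower row is exact by Proposition~\ref{admpr}. The right vertical arrow is the unit. It is an isomorphism because $C$ is concentrated in level $n$. So the middle arrow is an isomorphism.

(3) Suppose that $H\subset G'$ is nonzero and finitely generated, with $H\cap G=0$. Then $H$ embeds in $\omega C_0$ for some finite $C_0\subset C$, so $H$ lies in $\D_n$. After shrinking $H$, we may identify it with a nonzero subobject of $\omega T$, where $T$ is simple and $\ell(T)\le n$.

Since $G'$ is $n$-injective, $\Ext^1(\omega T/H,G')=0$. The inclusion of $H$ therefore extends to a morphism $u:\omega T\to G'$. Its adjoint maps $T$ into $(\Theta G')_{\le n}\simeq E$. As $T$ is simple and $Y$ is essential in $E$, the image lies in $Y\subset\iota G$. Thus $u$ takes values in $G$, which contradicts $H\cap G=0$.
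\end{proof}

\begin{theo}\label{hull}
Let $G$ be admissible. Put $G_{-1}=G$, and obtain $G_n$ from $G_{n-1}$ by Proposition~\ref{step}; write $Y_n\subset E_n$ for the objects used in that step. Then $J=\bigcup_nG_n$ is the envelope of $G$. The functors $J$ and $J/G$ are admissible, and $(\Theta J)_{\le n}\simeq E_n$. Moreover $J(V)=G_n(V)$ for $n\ge\ell(\nu V)$.
\end{theo}

\begin{proof}
The quotient $\Theta G_m/\Theta G_{m-1}=\I(E_m/Y_m)$ vanishes in levels $<m$, and $\Theta$ commutes with increasing unions. So $(\Theta J)_{\le n}=(\Theta G_n)_{\le n}\simeq E_n$. With \eqref{value}, this gives the last assertion.

A finite object of $\F_\Gr$ has a resolution by finitely generated projectives. Hence filtered colimits of perfect objects are perfect, and $\iota J/\Theta J$ is perfect. So $J$ is admissible and $n$-injective for every $n$. By Proposition~\ref{admpr} and Theorem~\ref{dev}, $\Ext^1(F,J)=0$ for all finitely generated $F$. Thus $J$ is injective. It is an increasing union of essential extensions of $G$, so it is the envelope of $G$. The quotient $J/G$ is admissible by Proposition~\ref{admpr}.
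\end{proof}

\section{Classification and finiteness}

\subsection{The indecomposable injectives}

Let $S$ be simple of level $m$. Theorem~\ref{hull} applies to $\omega S$ and gives the second assertion of Theorem~\ref{B}. Since $(\I S)_{\le m}=S$, we have $Y_n=E_n=0$ for $n<m$. Moreover $Y_m=S$ and $G_m=\omega E_m$, and $E_m$ is concentrated in level $m$. Thus
\begin{equation}\label{low}
(\Theta J_S)_{\le m-1}=0,\qquad \operatorname{soc}\,(\Theta J_S)_{\le m}=S.
\end{equation}
The first equality and Corollary~\ref{test} give
\begin{equation}\label{hom0}
\Hom(F,J_S)=0\qquad\text{for $F$ in $\D_{m-1}$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{B}, first assertion]
Let $H,H'\subset\omega S$ satisfy $H\ne0$ and $H\cap H'=0$. Then $H'$ embeds in $\omega S/H$, which lies in $\D_{m-1}$. So $H'=0$ by \eqref{hom0}, and $J_S$ is indecomposable. By \eqref{low}, $J_S$ determines $S$.

By Theorem~\ref{dev}, an indecomposable injective $J$ contains a nonzero subobject $H$ of some $\omega S$. Both $J$ and $J_S$ are then envelopes of $H$.
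\end{proof}

\subsection{Growth}

\begin{proof}[Proof of Theorem~\ref{B}, third assertion]
Put $X_m=E_m$ and $X_n=E_n/Y_n$ for $n>m$. We construct non-decreasing sequences $(a_n)_{n\ge m}$ and $(b_n)_{n\ge m}$ such that:
\begin{itemize}
\item[(a)] $E_n$ is a direct summand of $(\iota I_{R^{a_n}})_{\le n}^{\oplus b_n}$;
\item[(b)] each $X_n(V\oplus-,B)$ is a direct summand of $E_n(V\oplus-,B)$.
\end{itemize}
We have $I_{R^a}(V\oplus-)=I_{R^a}(V)\otimes I_{R^a}$. So (a) and (b) imply that $X_n(R^v\oplus-,B)$ is a summand of a sum of $b_n|R|^{va_n}$ copies of $I_{R^{a_n}}$. In particular it is injective in $\F$.

For $n=m$, take $b_m=1$ and $a_m$ such that $S$ is nonzero on some pair $(R^{a_m},W)$; then (a) follows from \eqref{std}.

Let $n>m$. By Proposition~\ref{admpr}, $Y_n$ has a filtration with layers $(\I X_j)_{\le n}$ for $m\le j<n$. For $\ell(W)\le n$, the induced filtration of $Y_n(V\oplus-,W)$ has injective layers, so
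$$Y_n(V\oplus-,W)\simeq\bigoplus_{B\subset W,\ m\le\ell(B)<n}X_{\ell(B)}(V\oplus-,B).$$
This functor is injective, which proves (b). For $V=R^n$ it embeds in $I_{R^{a_{n-1}}}^{\oplus b_n}$, where
$$b_n=|\Gr(R^n)|\,|R|^{na_{n-1}}\,b_{n-1}.$$
Put $a_n=n+a_{n-1}$. The embedding is given by $b_n$ linear forms on $Y_n(R^{a_n},W)$. The same forms define a morphism $Y_n\to I_{(R^{a_n},W)}^{\oplus b_n}$. Letting $W$ vary and using \eqref{std}, we obtain a morphism $Y_n\to(\iota I_{R^{a_n}})^{\oplus b_n}$ whose kernel is killed by $\sigma_n$. It is a monomorphism by Lemma~\ref{faith}, which proves (a).

A submodule of $\nu R^n$ has $O(n)$ generators, so $\log|\Gr(R^n)|=O(n^2)$. Hence $a_n=O(n^2)$ and $\log b_n=O(n^4)$. With $n=\max(m,v\,\ell(\nu R))$, we get
$$\dim J_S(R^v)=\dim E_n(R^v,\nu R^v)\le b_n|R|^{va_n},$$
which is the required bound.
\end{proof}

\subsection{Injective resolutions}

Let $\C$ be the class of functors that have an injective resolution with admissible terms. The minimal resolution is a direct summand of every injective resolution, so it is equivalent to ask that the minimal one has admissible terms. In particular $\C$ is closed under direct summands.

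\begin{pr}\label{res}
The class $\C$ contains every finitely generated functor. If $F$ lies in $\C$ and embeds in an admissible injective $J$, then $J/F$ lies in $\C$.
\end{pr}

\begin{proof}
By Theorem~\ref{hull}, $\C$ contains the admissible functors, hence the $\omega S$. It is closed under extensions by the horseshoe lemma. It is closed under kernels of epimorphisms, by taking the shifted cone of a morphism of resolutions. Theorem~\ref{dev} now gives $\D_n\subset\C$ by induction on $n$.

For the second assertion, let $J'$ be the envelope of $F$. Schanuel's lemma gives $(J/F)\oplus J'\simeq J\oplus(J'/F)$, and the right side lies in $\C$.
\end{proof}

This proves Theorem~\ref{A} in describing characteristic.

\subsection{Arbitrary characteristic}\label{mixed}

In this subsection $R$ is any finite ring and $K$ any field. The following fact is known (see \cite{DG}); we include the short argument.

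\begin{lm}\label{cross}
If $|R|$ is invertible in $K$, the functors $P_V$ and $I_V$ are finite.
\end{lm}

\begin{proof}
We may enlarge $K$ so that it contains the $|R|$-th roots of unity. The character group of $\Hom(V,U)$ is $\Hom_R(U,\nu V)$. The Fourier transform therefore identifies $P_V$ with $K^{\Hom_R(-,\nu V)}$. A surjection $V_1\to\nu V$ from a free module embeds this functor in $I_{V_1}$. By Theorem~\ref{noeth}, $P_V$ is noetherian and artinian. The case of $I_V$ is dual.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Write $R=R'\times R''$, where $|R''|$ is invertible in $K$ and $R'$ is either zero or in describing characteristic. The categories $\E$ and $\E'\times\E''$ of free modules have the same idempotent completion, so we may regard objects of $\F$ as bifunctors $H(V',V'')$. Let $\C$ be the class defined above for $R'$. If $R'=0$, let it be the class of finite-dimensional vector spaces.

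Consider the bifunctors $H$ such that:
\begin{itemize}
\item[(i)] each $H(-,V'')$ lies in $\C$;
\item[(ii)] there is a $U$ in $\E''$ on which every nonzero subquotient of every $H(V',-)$ is nonzero.
\end{itemize}
A finitely generated $H$ satisfies (i) by Proposition~\ref{res}. It satisfies (ii) by Lemma~\ref{cross}, because all the $H(V',-)$ are quotients of sums of copies of a single standard projective.

Given (i) and (ii), let $J$ be the envelope of $H(-,U)$. Put $(J\boxtimes I_U)(V',V'')=J(V')\otimes I_U(V'')$. This bifunctor takes finite-dimensional values. It is injective, because $\Hom(L,J\boxtimes I_U)=\Hom(L(-,U),J)$ for every bifunctor $L$.

The inclusion $H(-,U)\subset J$ gives a morphism $H\to J\boxtimes I_U$. Its kernel vanishes on $U$, so it is zero by (ii). Its cokernel satisfies (i) by Proposition~\ref{res} and (ii) by Lemma~\ref{cross}. Iterating, we obtain an injective resolution of $H$ with finite-dimensional values, of which the minimal resolution is a summand.

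Finally, an indecomposable injective is the envelope of any of its nonzero finitely generated subobjects.
\end{proof}

\begin{rem}
Finite generation cannot be weakened to finite-dimensionality of the values. Over $\FF$, the envelope of $\bigoplus_{d\ge1}\Lambda^d$ is infinite-dimensional on a line, because every $\Lambda^d$ is a composition factor of $P_{\FF}$.
\end{rem}

\section{Multiplicities}

\begin{proof}[Proof of Theorem~\ref{C}]
For finitely generated $F$ put $h(F)=\dim\Hom(F,J_S)/\dim\End(S)$. This number is finite by Theorem~\ref{A}, and it is additive because $J_S$ is injective. If $0\ne H\subset\omega S$, then Theorem~\ref{dev}, \eqref{hom0} and \eqref{low} give
$$\Hom(H,J_S)\simeq\Hom(\omega S,J_S)\simeq\Hom(S,\Theta J_S)\simeq\End(S).$$
So $h(H)=1$, and hence $[F:S]\le h(F)$.

We prove the opposite inequality by induction on $\dim\Hom(F,J_S)$. It is clear if this dimension is zero. Otherwise take a nonzero $f:F\to J_S$, and put $F'=\ker f$ and $F''=f^{-1}(\omega S)$. Since $\omega S$ is essential in $J_S$, the quotient $F''/F'$ is a nonzero subobject of $\omega S$. So $h(F')+h(F/F'')=h(F)-1$, and by induction
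$$[F:S]\ge[F':S]+1+[F/F'':S]\ge h(F).\qedhere$$
\end{proof}

\begin{cor}
For given $S$ and $n$, only finitely many simple objects $T$ of level $n$ satisfy $[\omega T:S]\ne0$. If $\ell(T)\le\ell(S)$, then $[\omega T:S]$ is $1$ for $T\simeq S$ and $0$ otherwise.
\end{cor}

\begin{proof}
We have $\Hom(\omega T,J_S)=\Hom(T,\Theta J_S)$. The object $(\Theta J_S)_{\le n}$ is artinian, so it has a finite socle. The second assertion follows from \eqref{low}.
\end{proof}

\section{Tensor products and the Grothendieck ring}\label{s8}

The first result is the consequence of his conjecture that Djament drew in \cite[Corollary 4.4]{Dj}. We recall his argument.

\begin{pr}\label{tens}
For every finite ring $R$ and field $K$, the tensor product of two injective objects of $\F$ is injective.
\end{pr}

\begin{proof}
We may assume that one factor $J$ is indecomposable. The functor $-\otimes I_V$ has the exact left adjoint $F\mapsto F(-\oplus V)$, so $J\otimes I_V$ is injective. By Theorem~\ref{A}, $J\otimes-$ commutes with products. Every injective is a summand of a product of functors $I_V$, and the result follows.
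\end{proof}

\begin{lm}\label{mon}
For all functors $G$ and $G'$, we have $\Theta(G\otimes G')=\Theta G\otimes\Theta G'$.
\end{lm}

\begin{proof}
A tensor product of finite objects of $\F_\Gr$ is levelwise artinian, hence locally finite. So the right side is contained in the left. The quotient of $\iota G\otimes\iota G'$ by the right side embeds in
$$\big((\iota G/\Theta G)\otimes\iota G'\big)\oplus\big(\iota G\otimes(\iota G'/\Theta G')\big).$$
It therefore suffices to show that if $Z$ has no nonzero finite subobject, then neither has $Z\otimes Z'$.

Let $x\in(Z\otimes Z')(V,W)$ generate a finite subobject. Let $\lambda$ be a linear form on $Z'(V,W)$ and put $z=(1\otimes\lambda)x$. In the notation of Lemma~\ref{ann}, $u_z=(1\otimes\lambda\pi_*)\circ u_x$, where $\pi:V\oplus U\to V$ is the projection. That lemma shows that $z$ generates a finite subobject, so $z=0$. As $\lambda$ is arbitrary, $x=0$.
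\end{proof}

\begin{proof}[Proof of Theorem~\ref{Dthm}, first two assertions]
Let $I_T$ be the envelope of a simple object $T$ of $\F_\Gr$. It is a summand of some $I_c$ with $c$ of level $\ell(T)$. So it is levelwise artinian and vanishes in levels $<\ell(T)$. The levelwise artinian injectives are therefore the sums $\bigoplus I_T^{\oplus a_T}$ such that
\begin{equation}\label{cond}
\sum_{\ell(T)=n}a_T<\infty\quad\text{for every $n$.}
\end{equation}

Let $J$ be injective in $\F$. Then $\iota J$ is injective, because $\omega$ is exact. Its indecomposable summands either are of the form $I_T$ or have no simple subobject. So $\Theta J$ is a sum of objects $I_T$, and $\iota J/\Theta J$ is perfect. Thus $J$ is admissible, in the sense of Definition~\ref{adm}, if and only if $\Theta J$ is levelwise artinian. Proposition~\ref{tens} and Lemma~\ref{mon} now show that admissible injectives are closed under tensor products, and that $\Theta$ induces a ring homomorphism.

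By Theorem~\ref{hull} and \eqref{low},
$$\Theta J_S\simeq I_S\oplus\bigoplus_{\ell(T)>\ell(S)}I_T^{\oplus c_{S,T}},$$
where the family $(c_{S,T})_T$ satisfies \eqref{cond}. The functor $\Theta$ commutes with direct sums. Hence $\bigoplus J_S^{\oplus a_S}$ is admissible exactly when $(a_S)$ satisfies \eqref{cond}, which is the definition given in the introduction.

Both Grothendieck groups are therefore $\prod_n\bigoplus_{\ell(S)=n}\mathbb Z$. The map induced by $\Theta$ is triangular for the level, with identity blocks on the diagonal. Solving level by level shows that it is bijective.
\end{proof}

We end with the basic example. Let $R$ be a field with $q$ elements. Let $K_n$ be the simple object of $\F_\Gr$ that is constant with value $K$ in level $n$ and zero elsewhere. Then $\omega K_n(V)$ has a basis indexed by the $n$-dimensional subspaces of $V$. For $R=K=\FF$ we have $\omega K_1=\bar P$, so the next result contains the third assertion of Theorem~\ref{Dthm}.

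\begin{pr}\label{example}
Let $J=J_{K_1}$. Then $\dim J(R^v)\ge q^{\lfloor v^2/4\rfloor}$ for $v\ge1$, and $J_{K_n}$ is a direct summand of $J\otimes J$ for every $n\ge2$.
\end{pr}

\begin{proof}
In the functor $K[\Gr]$ put $e_W=[0]-\sum_{L\subset W}[L]$, where $L$ runs over the lines of $W$. If $f$ is injective on $W$, then $f_*e_W=e_{f(W)}$. Otherwise $f_*e_W=0$. Indeed, the number of lines of $W$ killed by $f$ is then $1$ modulo $p$, and the number of lines of $W$ over a given line of $f(W)$ is divisible by $p$.

The subspaces of dimension at most $1$ span a subfunctor $K\oplus\omega K_1$ of $K[\Gr]$. We check that it is essential, a fact recalled for $q=2$ in \cite[Remark 4.2]{Dj}. Let $F\subset K[\Gr]$ be nonzero, and take $V$ of least dimension with $F(V)\ne0$. An element $\sum c_A[A]$ of $F(V)$ is killed by every projection $V\to V/B$ with $B\ne0$. Looking at the coefficient of $[0]$, we get $\sum_{A\subset B}c_A=0$ for all $B\ne0$. These equations determine the element from $c_0$, and $e_V$ satisfies them. So $F(V)$ is spanned by $e_V$, as required.

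Hence $K[\Gr]$ embeds in $K\oplus J$, and counting subspaces gives the lower bound. The formula $[W]\mapsto e_W\otimes[W]$ defines a monomorphism
$$\omega K_n\hookrightarrow K[\Gr]^{\otimes2}\subset K\oplus J^{\oplus2}\oplus(J\otimes J).$$
The last functor is injective, so $J_{K_n}$ is one of its summands. For $n\ge2$ it is isomorphic neither to $K=J_{K_0}$ nor to $J$, so it is a summand of $J\otimes J$.
\end{proof}

\begin{rem}
Let $R=K=\FF$ and $S=K_1$. The functor $G_1$ of Theorem~\ref{B} has a basis indexed by the pairs $(v,l)\in V\times V^*$ with $l(v)=1$. Take $V=\FF^2$. The elements of $G_1(V)$ killed by all maps $V\to\FF$ form the permutation module of $GL_2(\FF)$ on three letters, whose envelope has dimension $4$. The socle of $Y_2$ in level $1$ contributes $I_{(\FF,\FF)}(V,V)$, of dimension $3$, to $E_2(V,V)$. So $\dim J_S(V)=7$. This agrees with the value deduced from Powell's computations in \cite[Remark 4.2]{Dj}.
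\end{rem}

\end{document}
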